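\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\numberwithin{equation}{section}
\usepackage{enumitem}
\usepackage{thm-restate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bin}{\{0,1\}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\dig}{\mathsf{dig}}
\newcommand{\half}{\mathsf{half}}
\newcommand{\Tab}{\mathsf{Tab}}
\newcommand{\Pre}{\mathsf{Pre}}
\newcommand{\Post}{\mathsf{Post}}
\newcommand{\Pub}{\mathsf{Pub}}
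\newcommand{\GL}{\mathrm{GL}}

\title{Information-theoretic garbling of\\ modular exponentiation and inversion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A decomposable randomized encoding (DRE), or garbling scheme, assigns two labels to each input bit so that the labels selected by $x$ disclose only $f(x)$. Without cryptographic assumptions, polynomial-time DREs are known for formulas and branching programs. These models lie inside $\NC$, and only a few special examples are known beyond them.

We construct polynomial-time, statistically secure DREs for two classical problems not known to be in $\NC$: modular exponentiation with secret base and exponent, and modular inversion with secret argument and modulus. The constructions compose. Any constant-depth circuit of these operations and polynomial-size formulas can be garbled, with all intermediate values hidden.

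Our main tool converts affine labels modulo an arbitrary integer into Boolean labels. It also gives arithmetic garbling modulo every integer from one-way functions. For symmetric functions of period $q$, it gives statistical DREs whose labels have length quasipolynomial in $\log q$, regardless of the number of parties.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

A randomized encoding~\cite{IK00,AIK06} replaces a function $f$ by a simpler random function that carries the same information. We are interested in the decomposable variant, which abstracts Yao's garbled circuits~\cite{Yao86}.

\begin{definition}[Decomposable randomized encoding]\label{def:dre}
Let $X\subseteq\bin^n$ and $f\colon X\to\bin^k$. A DRE of $f$ consists of a garbler, a decoder and a simulator. The garbler samples strings $(Z_i^b)_{i\in[n],b\in\bin}$, called \emph{labels}, and the encoding of $x$ is $Z^x=(Z_i^{x_i})_{i\in[n]}$. The DRE has error $\varepsilon$ if the following hold for all $x\in X$.
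\begin{itemize}
\item \textsc{Correctness.} Given $Z^x$, the decoder outputs $f(x)$ with probability at least $1-\varepsilon$.
\item \textsc{Privacy.} Given $f(x)$, the simulator samples $Z^x$ up to total variation distance $\varepsilon$.
\end{itemize}
Its size is the length of $Z^x$.
\end{definition}

Much has recently been learned about size when running time is ignored. Holmgren and Wu~\cite{HW26} proved that some functions need size $\Omega(n^2)$, and determined which symmetric functions have linear size. Ball, Crawford-Kahrl, Podolskii and Prior~\cite{BCPP26} proved the tight bound $\Omega(n\log n)$ for perfect DREs of OR. Ball, Podolskii and Prior~\cite{BPP26} showed that size $n^{O(\log n)}$ suffices for every function, with algorithms that run in time $2^{O(n)}$.

Applications also need the three algorithms to be efficient. Whether every polynomial-time function has an efficient DRE is a long-standing open problem~\cite{IK00,AIK06,App17}. The known general constructions handle formulas and several kinds of branching programs~\cite{Kil88,FKN94,IK02}, all of which lie inside $\NC$.

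The examples beyond these models come from random self-reducibility. They include quadratic residuosity~\cite{AIK06}, and there are related secret-sharing schemes for residuosity and coprimality~\cite{BI05}. To see their limitation, fix a prime $p$ and an exponent $e$. For a random $\rho\in\Z_p^*$, the pair $(\rho x,\rho^e)$ encodes $x^e\bmod p$. But this hands $x^e$ to the decoder. To use $x^e$ as a hidden intermediate value, the decoder should instead obtain \emph{labels} for its bits. To our knowledge, no efficient DRE was known even for the least significant bit of $x^e\bmod p$, or of $x^{-1}\bmod p$.

\subsection{Our results}

Throughout, $\kappa$ is the statistical security parameter and integers are written in binary. In particular, moduli may be exponentially large.

\subsubsection{Garbling number-theoretic circuits}

\begin{definition}[Number-theoretic circuit]\label{def:circuit}
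A number-theoretic circuit has wires carrying bit strings, and gates of three types.
\begin{itemize}
\item \textsc{Formula.} Each output bit is given by a Boolean formula in the input bits.
\item \textsc{Exponentiation.} The gate maps $(x,e)$ to $x^e\bmod m$, for $x\in\Z_m^*$ and $e\ge0$. The modulus $m$ is part of the description of the gate.
\item \textsc{Inversion.} The gate maps $(a,m)$ to $a^{-1}\bmod m$, for $m\ge2$ and $\gcd(a,m)=1$. Here both $a$ and $m$ are wire values.
\end{itemize}
The size of the circuit is its description length plus the total width of its wires. Its domain consists of the inputs on which every gate receives a legal argument.
\end{definition}

Modular exponentiation and inversion are standard examples of polynomial-time problems with no known $\NC$ algorithm~\cite{GHR95}. Our main theorem garbles them anyway.

\begin{restatable}{theorem}{thmmain}\label{thm:main}
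Fix a constant $D$. Every number-theoretic circuit of size $s$ and depth $D$ has a DRE with error $2^{-\kappa}$ whose garbler, decoder and simulator run in time $\poly(s,\kappa)$.
\end{restatable}

The theorem is unconditional, and no modulus has to be factored. It covers, for instance, any polynomial-size formula applied to an RSA decryption with a secret exponent, to a Diffie--Hellman key in $\Z_p^*$, or to the B\'ezout coefficients of two secret coprime integers. By sending the labels through oblivious transfer, two semi-honest parties can evaluate any such function in one round of parallel transfers, efficiently and with statistical security.

Exponentiation is an instance of a more general statement. Call a family of finite groups $G$ \emph{explicit} if elements have unique encodings as bit strings, multiplication has efficiently constructible polynomial-size formulas, and uniform elements can be sampled efficiently.

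\begin{restatable}{theorem}{thmrep}\label{thm:rep}
Theorem~\ref{thm:main} remains true if we also allow gates from a polynomial-time computable family of homomorphisms $\varphi\colon G\to\GL_d(\Z_m)$, where $G$ is explicit.
\end{restatable}

There is no restriction on the depth or the space needed to compute $\varphi$.

\subsubsection{Arithmetic and symmetric extensions}

\paragraph{Arithmetic extension.}
Applebaum, Ishai and Kushilevitz~\cite{AIK14} introduced an arithmetic analogue of DREs. In an \emph{affine encoding} over $\Z_m$, the garbler samples a string $T$ and vectors $\alpha_i,\beta_i$ over $\Z_m$. The encoding of $x\in\Z_m^n$ is $(T,\alpha_1x_1+\beta_1,\ldots,\alpha_nx_n+\beta_n)$. Correctness and privacy are as in Definition~\ref{def:dre}.

The constructions of~\cite{AIK14} are for computations over bounded integers. Later work on modular arithmetic and bit decomposition uses number-theoretic or lattice assumptions~\cite{BLLL23}, or random oracles and moduli of special form~\cite{LL24}. We show that, up to a polynomial loss, affine encodings over every $\Z_m$ are as powerful as Boolean ones.

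\begin{restatable}{theorem}{thmaffine}\label{thm:affine}
Let $m\ge2$. A DRE of size $S$ for $f\colon\Z_m^n\to\bin^k$, with inputs written in binary, can be converted into an affine encoding of $f$ over $\Z_m$. The new size and the additional running time are $\poly(S,n,\log m,\kappa)$, and the additional error is $2^{-\kappa}$. The conversion also preserves computational privacy.
\end{restatable}

Thus every polynomial-size Boolean formula in the bits of the $x_i$ has an efficient statistical affine encoding. With Yao's construction, one-way functions give computationally private affine encodings of all polynomial-size circuits, for every modulus.

\paragraph{Symmetric extension.}
A symmetric function has period $q$ if its value depends only on the Hamming weight modulo $q$. By~\cite{HW26}, bounded period characterizes the symmetric functions with labels of bounded length. The matching construction~\cite{BGIKMP14} has labels of $\log(q!)$ bits, and private table lookup reduces this to $O(q)$; see~\cite[Lemma~4]{BPP26}. The bound $2^{O((\log\log n)^2)}$ of~\cite{BPP26} grows with $n$. In the statistical setting we obtain an almost exponential saving over $O(q)$, for all $n$.

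\begin{restatable}{corollary}{corperiodic}\label{cor:periodic}
For all $n$ and $q\ge4$, every symmetric function $f\colon\bin^n\to\bin$ of period $q$ has a DRE with error $2^{-\kappa}$ and labels of length $\kappa^{O(1)}\cdot2^{O((\log\log q)^2)}$.
\end{restatable}

\subsection{Discussions and AI disclosure}

\paragraph{On earlier techniques.}
Blinding an argument and computing on it in public goes back to Bar-Ilan and Beaver~\cite{BB89}. It was used for exponentiation by Damg{\aa}rd, Fitzi, Kiltz, Nielsen and Toft~\cite{DFKNT06}, and for inversion with a secret modulus by Catalano, Gennaro and Halevi~\cite{CGH00}. These protocols use another round of interaction to feed the public result back into the computation. Our contribution is a way to do this without interaction.

We borrow three further ideas. Rounding two additive shares separately appears in homomorphic secret sharing~\cite{DHRW16,BKS19}. There a rounding disagreement is an error, whereas here it supplies the privacy. We also use coset coding against erasures~\cite{OW84}, and the near-uniformity of random subset sums~\cite{IN96}.

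\paragraph{On general circuits.}
We do not settle whether all polynomial-size circuits have efficient DREs. Each layer of our construction lengthens the labels by a polynomial factor, which is why the depth is constant. We also leave the worst-case size question of~\cite{HW26} untouched.

\paragraph{On the gates and the error.}
The modulus of an exponentiation gate is public, and both arithmetic gates require units. For a prime modulus the second restriction is harmless, because a formula can treat zero separately. We do not obtain gates for the gcd of arbitrary secret integers, or for scalar multiplication of a secret point on an elliptic curve. Our error is exponentially small, and we do not know how to make it zero.

\paragraph{AI disclosure.}
The results and the text of this paper were produced by Claude, an AI system.

\section{Proof overview}\label{sec:overview}

Consider the task of giving the decoder labels for $x^e\bmod p$, where $e$ is public.

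\paragraph{Making the value public.}
The garbler picks a random unit $\rho$ and uses a garbled formula to reveal $u=\rho x$. The decoder computes $w=u^e$ by itself. If it also had labels for $w$, a second garbled formula could divide by $\rho^e$. So it suffices to deliver the labels of a value $w$ that the decoder knows and the garbler does not, while hiding the opposite labels.

\paragraph{From pads to erasures.}
Suppose that the garbler knows a residue $K$ and a random bit $\Delta$, while the decoder knows only $w$ and
\[
V=K+w\Delta\pmod p.
\]
We call this a \emph{pad} for $w$. The decoder has two candidates for $(K,\Delta)$, namely $(V,0)$ and $(V-w,1)$.

View $\Z_p$ as a circle, and let the garbler announce the XOR of $\Delta$ with the bit that says which half contains $K$. If $V$ and $V-w$ lie in the same half, this reveals $\Delta$. Otherwise both candidates give the same announcement, and $\Delta$ stays hidden. We get an erasure channel whose erasure probability is proportional to the distance from $w$ to $0$.

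\paragraph{From erasures to exact digits.}
Coding over many pads gives a \emph{lock}, which opens if $w$ is within $p/8$ of a chosen point and stays closed at distance $p/4$ or more. In between there is no guarantee. This gap must be removed, since a decoder that sees both labels of a wire may break the next layer.

Combining locks for $w,2w,4w,\ldots$ gives the same kind of test on arbitrarily short arcs. We cover each half of the circle by $O(\log p)$ arcs that shrink geometrically towards its ends, so that all the uncertain regions remain inside that half. The result is an exact test for each binary digit of $w/p$.

\paragraph{Producing the pads.}
For a random unit $R$ and a random bit $b$, a formula can reveal $Ru^b$. The decoder raises it to the power $e$ and gets $R^ew^b$. For either value of $b$, this is an affine function of $w$ with coefficients known to the garbler. A random linear combination of many such values has the form $A+Bw$, where $B$ is a random subset sum and so looks uniform to the decoder. The garbler can then safely announce $B-\Delta$, which yields the pad $A+w\Delta$.

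For $w=a^{-1}\bmod m$ the pads are simpler: reveal $aK+\Delta$ and let the decoder multiply by $w$. The extra work in that case lies in hiding $m$.

\section{From modular pads to Boolean labels}\label{sec:digits}

We first fix some conventions. A \emph{label system} on $k$ bits is a family $W=(W_i^b)$ of $2k$ strings of a common length $L$. Relative to $y\in\bin^k$, the labels in $W^y=(W_i^{y_i})_i$ are \emph{active} and the others are \emph{inactive}.

\emph{Efficient} means polynomial time in $\kappa$, the label length and the size of the objects at hand. An error is \emph{small} if it is at most $2^{-\kappa}$ times such a polynomial. A logarithmic increase in $\kappa$ brings a small error below the original $2^{-\kappa}$. We write $\approx$ for small total variation distance. We treat sampling from $\Z_m$ or from an explicit group as exact, at the cost of a small error.

A \emph{formula} is an efficiently constructible polynomial-size Boolean formula for each output bit. Formulas are closed under a constant number of compositions. They compute comparisons, iterated sums, iterated products and division with remainder of integers~\cite{BCH86}.

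For $t\in\R/\Z$, let $\|t\|$ be its distance from $0$. Let $\half(t)=0$ if $t\in[0,1/2)$ and $\half(t)=1$ otherwise. For $2\le m\le2^\ell$ and $w\in\{0,\ldots,m-1\}$, put
\[
\dig_m(w)=\bigl(\half(2^iw/m)\bigr)_{0\le i<\ell}.
\]
This is the binary representation of $z=\lfloor2^\ell w/m\rfloor$. Since $w=\lceil mz/2^\ell\rceil$, a formula recovers $w$ from $m$ and $\dig_m(w)$.

All our results rest on the following lemma.

\begin{lemma}[Digit extraction]\label{lem:digits}
For all $\ell,L,\kappa$ there are $N=\poly(\ell,L,\kappa)$ and a formula $\Tab(m,K,\Delta,W)$, using additional uniform random bits, with the following property. Fix any $2\le m\le2^\ell$, $w\in\Z_m$, $V\in\Z_m^N$, and any label system $W$ on $\ell$ bits with label length $L$. Let $\Delta\in\bin^N$ be uniform, and set $K=V-w\Delta\in\Z_m^N$.
\begin{itemize}
\item The labels $W^{\dig_m(w)}$ can be computed efficiently from $(m,w,V)$ and $\Tab(m,K,\Delta,W)$, with small error.
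\item Replacing the labels that are inactive relative to $\dig_m(w)$ by zero strings changes the distribution of $\Tab(m,K,\Delta,W)$ by a small amount.
\end{itemize}
\end{lemma}

Note that $\Tab$ receives neither $w$ nor $V$. We assemble it from approximate tests.

\begin{lemma}[Locks]\label{lem:lock}
Let $M=512\kappa$, let $0\le e\le2\ell$ be an integer, and let $\gamma$ be a dyadic rational with $O(\ell)$ bits. There is a randomized formula that maps $m$, $K\in\Z_m^M$, $\Delta\in\bin^M$ and a bit $s$ to a string, called an \emph{$(e,\gamma)$-lock} containing $s$, such that the following holds. Fix $m,w,V$, let $\Delta$ be uniform, and set $K=V-w\Delta$ and $\theta=2^ew/m-\gamma$.
\begin{enumerate}[label=(\alph*)]
\item If $\|\theta\|\le1/8$, then $s$ can be computed efficiently from $(m,w,V)$ and the lock, with error at most $2^{1-\kappa}$.
\item If $\|\theta\|\ge1/4$, then the locks containing $0$ and $1$ are at total variation distance at most $2^{1-\kappa}$.
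\end{enumerate}
\end{lemma}

\begin{proof}
For each $j\in[M]$, sample $\sigma_j$ uniformly from $\{0,\frac1{64},\ldots,\frac{63}{64}\}$ and put
\[
h_j=\Delta_j\oplus\half\bigl(2^eK_j/m+\gamma\Delta_j+\sigma_j\bigr).
\]
Sample a uniform matrix $H\in\F_2^{(3M/8)\times M}$ and a uniform vector $r\in\F_2^M$. The lock is
\[
\bigl(\sigma,\ h,\ H,\ r,\ H\Delta,\ \langle r,\Delta\rangle\oplus s\bigr).
\]
It is computed by a formula.

Let $t_j=2^eV_j/m+\sigma_j\in\R/\Z$. Substituting $K_j=V_j-w\Delta_j$ gives
\[
h_j=\Delta_j\oplus\half(t_j-\theta\Delta_j).
\]
Let $E$ be the set of $j$ with $\half(t_j)\ne\half(t_j-\theta)$. This set can be computed from $(m,w,V,\sigma)$ and is independent of $\Delta$. Checking both values of $\Delta_j$ shows that
\begin{equation}\label{eq:erasure}
h_j=\begin{cases}\half(t_j)&\text{if }j\in E,\\ \half(t_j)\oplus\Delta_j&\text{if }j\notin E.\end{cases}
\end{equation}
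So $h$ reveals exactly the coordinates of $\Delta$ outside $E$.

The points $t$ with $\half(t)\ne\half(t-\theta)$ form two disjoint arcs of length $\|\theta\|$. Hence the events $j\in E$ are independent, and each has probability within $1/32$ of $2\|\theta\|$. By Hoeffding's inequality, except with probability $\exp(-M/512)\le2^{-\kappa}$, we have $|E|\le5M/16$ in case (a) and $|E|\ge7M/16$ in case (b).

In case (a), the columns of $H$ indexed by $E$ are linearly independent except with probability $2^{|E|-3M/8}\le2^{-M/16}$. Then \eqref{eq:erasure} and $H\Delta$ determine $\Delta$ by Gaussian elimination, and $s$ follows.

In case (b), the restriction of $r$ to $E$ lies outside the span of the restricted rows of $H$ except with probability $2^{3M/8-|E|}\le2^{-M/16}$. Then $\langle r,\Delta\rangle$ is uniform given $H\Delta$ and the coordinates of $\Delta$ outside $E$. It therefore hides $s$ perfectly.
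\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:digits}]
Put $\eta=2^{-\ell-2}$ and $\rho_j=2^{-j-3}$. A \emph{window} is a pair $(j,c)$ with $0\le j<\ell$ and $c\in\{2\rho_j,\frac12-2\rho_j\}$. We claim the following for $t\in\R/\Z$.
\begin{enumerate}[label=(W\arabic*)]
\item If $t\in[\eta,\frac12-\eta]$, then some window $(j,c)$ has $\|2^k(t-c)\|\le1/8$ for all $0\le k\le j$.
\item If $t\in[\frac12,1]$, then every window $(j,c)$ has $\|2^k(t-c)\|\ge1/4$ for some $0\le k\le j$.
\end{enumerate}
For (W1), the intervals $[\rho_j,3\rho_j]$ cover $[\eta,\frac38]$, and their mirror images cover $[\frac18,\frac12-\eta]$. So some window has $\|t-c\|\le\rho_j$, and $2^j\rho_j=1/8$.

For (W2), the interval $(c-2\rho_j,c+2\rho_j)$ is contained in $(0,\frac12)$, so $2^j\|t-c\|\ge1/4$. Let $k\le j$ be the least nonnegative integer with $2^k\|t-c\|\ge1/4$. Then $2^k\|t-c\|\le1/2$, and so this number equals $\|2^k(t-c)\|$.

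\paragraph{The table.}
For each $0\le i<\ell$, each $b\in\bin$, each bit $s$ of $W_i^b$ and each window $(j,c)$, choose fresh bits $s_0,\ldots,s_j$ uniformly subject to $s_0\oplus\cdots\oplus s_j=s$. Place $s_k$ in an $(e,\gamma)$-lock with
\[
e=i+k,\qquad\gamma=2^k(c+b/2-\eta).
\]
Each lock uses fresh randomness and its own $M$ coordinates of $(K,\Delta)$, so $N=O(\ell^3L\kappa)$ suffices. The table is the list of all locks. Given their contents, the locks are independent.

\paragraph{Analysis.}
The lock containing $s_k$ has $\theta=2^k(t-c)$, where
\[
t=2^iw/m-b/2+\eta\in\R/\Z.
\]
Suppose that $W_i^b$ is active. Then $2^iw/m-b/2$ lies in $[0,\frac12)$ and is a multiple of $1/(2m)\ge2\eta$. Hence $t\in[\eta,\frac12-\eta]$. By (W1) and Lemma~\ref{lem:lock}(a), all locks of some window can be opened, which recovers $s$.

Suppose that $W_i^b$ is inactive. Then $t$ is shifted by $1/2$ from the previous case, so it lies in $[\frac12,1]$. By (W2), every window has a lock to which Lemma~\ref{lem:lock}(b) applies. Replace the content of one such lock in each window by $0$. The remaining shares are uniform and independent, whatever $s$ is. Doing this for all bits of all inactive labels changes the table by a small amount, and leaves a distribution that does not depend on the inactive labels. The triangle inequality completes the proof.
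\end{proof}

\section{Garbling exponentiation and inversion}\label{sec:main}

We now turn to the two theorems on efficient DREs.

\thmmain*
\thmrep*

To compose gates, we ask each of them to deliver labels for its output.

\begin{definition}[Gadget]\label{def:gadget}
A \emph{gadget} for $g\colon X\to\bin^k$ consists of an efficient garbler, decoder and simulator. The garbler takes a \emph{target} label system $W$ on $k$ bits and samples a label system $Z$ on the input bits. The other two algorithms do not receive $W$. For every fixed $W$ and $x\in X$, up to a small error, the decoder computes $W^{g(x)}$ from $Z^x$, and the simulator samples $Z^x$ from $W^{g(x)}$.

In an \emph{open gadget}, the decoder and the simulator also receive $x$.
\end{definition}

A gadget with target $W_i^b=b$ is a DRE. An open gadget protects only the inactive labels, and is a form of partial garbling~\cite{IW14}.

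We use the classical fact that formulas have efficient DREs with zero error~\cite{Kil88,IK02,AIK06}. It has the following consequence.

\begin{lemma}[Formulas]\label{lem:formula}
Let $g(x,r)$ be a formula. From $W$ and $r$, one can efficiently sample labels $Z$ for $x$ such that $Z^x$ can be decoded to $W^{g(x,r)}$ and simulated from $W^{g(x,r)}$. Decoding and simulation are efficient and exact, and do not use $r$. In particular, every formula has a gadget.
\end{lemma}

\begin{proof}
Take a DRE of the formula $(x,r,W)\mapsto W^{g(x,r)}$. Append the labels selected by $(r,W)$ to both labels of $x_1$, and pad all labels to a common length.
\end{proof}

The remaining gates are supplied by two lemmas, proved in Sections~\ref{sec:rep} and~\ref{sec:inv}.

\begin{lemma}\label{lem:rep}
Every polynomial-time computable homomorphism $\varphi\colon G\to\GL_d(\Z_m)$ on an explicit group has a gadget.
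\end{lemma}

\begin{lemma}\label{lem:inv}
The map $(a,m)\mapsto a^{-1}\bmod m$, on coprime $\ell$-bit integers with $m\ge2$, has a gadget.
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:rep}]
Polynomially many gadgets can run in parallel, even on shared inputs. We run them independently and concatenate the labels of each input bit. The errors add.

Gadgets also compose in sequence. To garble $h\circ g$ with target $W$, run the gadget of $h$ on $W$ to get $Y$, and then the gadget of $g$ on $Y$ to get $Z$. For each fixed $Y$, the string $Z^x$ can be decoded to $Y^{g(x)}$ and simulated from it. Over the choice of $Y$, the string $Y^{g(x)}$ can be decoded to $W^{h(g(x))}$ and simulated from it. Composing the decoders and the simulators gives a gadget. Time remains polynomial and error remains small after a constant number of such steps.

The group $\Z_m^*$ is explicit, since rejection sampling finds uniform units efficiently. Each map $x\mapsto x^{2^i}$ is a homomorphism to $\GL_1(\Z_m)$, computable with $i$ squarings. Given these values and the bits $e_i$ of $e$, a formula computes $x^e=\prod_{i:e_i=1}x^{2^i}\bmod m$. So exponentiation has a gadget by Lemmas~\ref{lem:formula} and~\ref{lem:rep}.

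With Lemma~\ref{lem:inv}, every type of gate now has a gadget. Arrange the circuit in $D$ layers by inserting identity gates, compose the layers, and use the target $W_i^b=b$.
\end{proof}

\subsection{Reduction to public inputs}

The first step in both proofs is to pass to an open gadget.

\begin{lemma}[Blinding]\label{lem:blind}
Suppose that $\psi$ has an open gadget. Let $\Pre$ and $\Post$ be formulas, and let $r$ and $U$ be efficiently samplable random variables. Assume that for every $x$ in the domain of $g$, the value $u=\Pre(x,r)$ always lies in the domain of $\psi$, that $u\approx U$, and that $\Post(x,r,\psi(u))=g(x)$ except with small probability. Then $g$ has a gadget.
\end{lemma}

\begin{proof}
Given the target $W$, the garbler samples $r$ and works backwards.
\begin{enumerate}
\item Apply Lemma~\ref{lem:formula} to $\Post$, with parameter $r$ and target $W$. This gives labels $A$ for $x$ and $B$ for the last argument.
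\item Run the open gadget of $\psi$ with target $B$. This gives labels $C$ for $u$.
\item Apply Lemma~\ref{lem:formula} to $\Pre$, with parameter $r$ and target labels $(b,C_i^b)$. This gives labels $\tilde A$ for $x$.
\end{enumerate}
The encoding of $x$ is $(A^x,\tilde A^x)$. The decoder obtains $(u,C^u)$ from $\tilde A^x$, then $B^{\psi(u)}$, and finally $W^{g(x)}$.

For privacy we undo the steps one at a time. Given $(r,A,B,C)$, the string $\tilde A^x$ can be simulated from $(u,C^u)$. Given $(r,A,B)$, the string $C^u$ can be simulated from $(u,B^{\psi(u)})$ with small error. Given $r$, the pair $(A^x,B^{\psi(u)})$ can be simulated from $W^{\Post(x,r,\psi(u))}$. So, up to a small error, the encoding is a fixed efficient randomized function of
\[
\bigl(u,\,W^{\Post(x,r,\psi(u))}\bigr)\approx\bigl(u,\,W^{g(x)}\bigr)\approx\bigl(U,\,W^{g(x)}\bigr).\qedhere
\]
\end{proof}

To build an open gadget, it is enough to say what should be published.

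\begin{lemma}[Publishing]\label{lem:publish}
Let $\Pub(u,r)$ be a formula, where $r$ is sampled efficiently from the target $W$, independently of $u$. Suppose that the following hold for every $W$ and every $u$ in the domain of $\psi$.
\begin{itemize}
\item $W^{\psi(u)}$ can be computed efficiently from $u$ and $\Pub(u,r)$, with small error.
\item Zeroing the labels that are inactive relative to $\psi(u)$ changes the distribution of $\Pub(u,r)$ by a small amount.
\end{itemize}
Then $\psi$ has an open gadget.
\end{lemma}

\begin{proof}
Sample $r$, and apply Lemma~\ref{lem:formula} to $\Pub$ with target labels $0$ and $1$. The encoding of $u$ can be decoded to $\Pub(u,r)$ and simulated from it. The open simulator knows $u$ and the active labels. It sets the inactive labels to zero and samples $\Pub(u,r)$ itself.
\end{proof}

\subsection{Homomorphisms}\label{sec:rep}

We use the leftover hash lemma for subset sums~\cite{IN96} in the following form. Let $A$ be a finite abelian group, and let $c\in A^M$ and $b\in\bin^M$ be uniform and independent. Then $(c,\sum_tb_tc_t)$ is within total variation distance $\frac12\sqrt{|A|/2^M}$ of uniform. Indeed, two distinct choices of $b$ give the same sum with probability $1/|A|$ over $c$, and the bound follows from Cauchy--Schwarz.

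\begin{proof}[Proof of Lemma~\ref{lem:rep}]
Put $\ell=\lceil\log_2m\rceil$. For $u\in G$ and $w=\varphi(u)$, let $\psi(u)$ list $\dig_m(w_{ij})$ for all $i,j\in[d]$.

It suffices to give an open gadget for $\psi$. Indeed, take $r=(\rho,\varphi(\rho)^{-1})$ for a uniform $\rho\in G$. Then $u=\rho x$ is uniform, and a formula computes $\varphi(x)=\varphi(\rho)^{-1}w$ from $r$ and $\psi(u)$. So Lemma~\ref{lem:blind} applies.

\paragraph{One pad.}
Fix an entry $(i,j)$ and put $M=d\ell+2\kappa$. The garbler samples a uniform bit $\delta$. For $t\in[M]$ it samples a uniform element $R_t\in G$, a uniform bit $b_t$, and a uniform row vector $c_t\in\Z_m^d$. It computes
\[
A=\sum_{t:b_t=0}c_t\varphi(R_t),\qquad B=\sum_{t:b_t=1}c_t\varphi(R_t),\qquad C=B-\delta\mathbf e_i,
\]
where $\mathbf e_i$ is the $i$th unit row vector. None of this depends on $u$. The formula $\Pub$ outputs
\[
O=(Y,c,C),\qquad\text{where }Y_t=R_tu^{b_t}.
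\]
Thus $\Pub$ needs only group multiplications, and never evaluates $\varphi$.

Knowing $u$ and $O$, the decoder computes $w$ and
\begin{equation}\label{eq:pad}
\sum_tc_t\varphi(Y_t)-Cw=A+Bw-(B-\delta\mathbf e_i)w=A+\delta\mathbf e_iw.
\end{equation}
Let $v(O)$ be the $j$th coordinate of the left side. Then $A_j=v(O)-w_{ij}\delta$ always holds.

We claim that $O$ is almost independent of $\delta$. The tuple $Y$ is uniform and independent of $(b,c,\delta)$, so we may condition on it. We have
\[
B=\sum_tb_tc'_t,\qquad\text{where }c'_t=c_t\varphi(Y_t)w^{-1}.
\]
The matrices $\varphi(Y_t)w^{-1}$ are invertible, so $c\mapsto c'$ is a bijection and $c'$ is uniform. By the leftover hash lemma, $(c,B)$ is within $2^{-\kappa}$ of uniform. It is also independent of $\delta$. Hence $(O,\delta)$ is within $2^{-\kappa}$ of $(O',\delta)$, where $O'$ is uniform and independent of $\delta$.

\paragraph{The open gadget.}
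For each entry $(i,j)$, run $N$ independent copies of this procedure, with $N$ from Lemma~\ref{lem:digits}. Collect the values $A_j$ in a vector $K$ and the bits $\delta$ in a vector $\Delta$. Publish all the tuples $O$ together with $\Tab(m,K,\Delta,W_{ij})$, where $W_{ij}$ is the part of the target that belongs to this entry.

By \eqref{eq:pad}, we have $K=V-w_{ij}\Delta$, where $V$ lists the values $v(O)$. So, for fixed $u$ and $W$, everything published is a randomized function of the pairs $(O,\delta)$. Replace these pairs by $(O',\delta)$, at a small cost, and condition on all the tuples $O'$. Now $V$ is fixed and $\Delta$ is uniform, independently for each entry. Lemma~\ref{lem:digits} gives both hypotheses of Lemma~\ref{lem:publish}.
\end{proof}

\subsection{Inversion with a secret modulus}\label{sec:inv}

Blinding will produce random pairs of integers, which need not be coprime. We therefore construct an open gadget on all pairs. Its treatment of the two cases is in the spirit of the coprimality scheme of Beimel and Ishai~\cite{BI05}.

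\begin{lemma}\label{lem:open-inv}
For $\ell$-bit integers $a\ge0$ and $m\ge2$, define
\[
\iota(a,m)=\begin{cases}\dig_m(a^{-1}\bmod m)&\text{if }\gcd(a,m)=1,\\ 0^\ell&\text{otherwise.}\end{cases}
\]
Then $\iota$ has an open gadget.
\end{lemma}

\begin{proof}
The garbler does not know $m$. To supply a uniform residue, it samples an integer of $\ell+\kappa$ bits, which the formula $\Pub$ reduces modulo $m$. This costs a small error, so we treat these residues as uniform. The formula has three outputs, built from independent randomness.
\begin{enumerate}[label=(\roman*)]
\item The vector $Y=aK+\Delta\in\Z_m^N$, for uniform $K\in\Z_m^N$ and $\Delta\in\bin^N$.
\item The string $\Tab(m,K,\Delta,W)\oplus P$, with $K$ and $\Delta$ from (i). Each bit of the mask $P$ is $\bigoplus_{t=1}^{\kappa}\half(R_t/m)$ for fresh uniform $R_1,\ldots,R_\kappa\in\Z_m$. All the products $aR_t\bmod m$ are output too.
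\item For each bit $s$ of $W^{0^\ell}$, the residue $aS+s\bmod m$ for a fresh uniform $S\in\Z_m$.
\end{enumerate}
In (ii) we use that $\Tab$ is a formula in all its arguments, including $m$. Let $g=\gcd(a,m)$, which the decoder can compute. We check the hypotheses of Lemma~\ref{lem:publish}.

\paragraph{The case $g=1$.}
Let $w=a^{-1}\bmod m$. The decoder recovers every $R_t$, removes the mask, and computes $V=wY=K+w\Delta$. The vector $V$ is uniform and independent of $\Delta$. Conditioned on $V$, Lemma~\ref{lem:digits} shows that the active labels can be recovered, and that zeroing the others changes the table by a small amount. Part (i) is determined by $V$. Part (ii) is obtained from the table using independent randomness. Part (iii) is uniform and independent of the rest, whatever $W$ is.

\paragraph{The case $g>1$.}
The active labels are $W^{0^\ell}$, and the decoder obtains them by reducing part (iii) modulo $g$. The inactive labels enter only through the masked table.

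Given $aR_t\bmod m$, the point $R_t/m$ is uniform among $g$ equally spaced points of $\R/\Z$. Each half of the circle contains $\lfloor g/2\rfloor$ or $\lceil g/2\rceil$ of them. So the conditional mean of $(-1)^{\half(R_t/m)}$ is at most $1/3$ in absolute value. Given all the products, the bits of $P$ are therefore independent with bias at most $3^{-\kappa}$. They are also independent of the table and of parts (i) and (iii). Hence the masked table can be replaced by a uniform string at a small cost.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:inv}]
Put $k=\ell+\kappa+10$, and let $I$ be the set of integers in $[2^k,2^{k+1})$. For uniform $R\in I$ and uniform $\rho\in\{0,\ldots,2^k-1\}$, define
\[
c=m\lfloor R/m\rfloor+(\rho a\bmod m).
\]
Then $c\equiv\rho a\pmod m$ and $2\le c<2^{k+2}$.

We claim that $c$ is close to uniform on $I$. Since $a$ is a unit, $\rho a\bmod m$ is within $m/2^k$ of a uniform residue. Conditioned on $\lfloor R/m\rfloor$, the residue $R\bmod m$ is uniform, unless $R$ lies in an incomplete block at one end of $I$. That event has probability at most $2m/2^k$. So the distributions of $c$ and $R$ are within $3m/2^k\le2^{-\kappa}$.

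Let $\Pre$ output $2\kappa$ independent copies of $c$, grouped into $\kappa$ pairs. This output is close to uniform on $I^{2\kappa}$ for every legal $(a,m)$. Let $\psi$ apply $\iota$, on integers of $k+2$ bits, to each pair. Independent copies of Lemma~\ref{lem:open-inv} give an open gadget for $\psi$.

Two uniform elements of $I$ share a prime factor with probability at most
\[
\sum_{\substack{p<2^{k+1}\\ p\text{ prime}}}\left(\frac1p+2^{-k}\right)^2\le0.453+(2k+4)2^{-k}<\frac12.
\]
So, except with small probability, some pair is coprime. A pair is coprime exactly when its value under $\iota$ is nonzero.

The formula $\Post$ recomputes the pairs and selects the first pair $(c,c')$ with a nonzero value. Let $\rho,\rho'$ be the multipliers used for this pair. From the digits, $\Post$ recovers $\lambda=c^{-1}\bmod c'$, and then the integer $\mu=(1-\lambda c)/c'$. We have
\[
1=\lambda c+\mu c'\equiv(\lambda\rho+\mu\rho')\,a\pmod m.
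\]
Thus $\Post$ outputs $(\lambda\rho+\mu\rho')\bmod m=a^{-1}\bmod m$. All hypotheses of Lemma~\ref{lem:blind} hold.
\end{proof}

\section{Arithmetic and symmetric extensions}\label{sec:extensions}

An affine encoding can produce pads directly, so both extensions follow quickly from Lemma~\ref{lem:digits}.

\subsection{Affine encodings for every modulus}

\thmaffine*

\begin{proof}
Sample the labels of the given DRE. It suffices to give, independently for each coordinate $x\in\Z_m$, an affine encoding of $W^x$, where $W$ is the label system for the bits of that coordinate. The decoder and the simulator must not depend on $W$.

Sample a uniform $r\in\Z_m$. Consider the formula that maps $\dig_m(u)$ and $r$ to the binary representation of $(u-r)\bmod m$. Apply Lemma~\ref{lem:formula} to it, with parameter $r$ and target $W$, and let $B$ be the resulting labels for the digits. Sample uniform $K\in\Z_m^N$ and $\Delta\in\bin^N$. The encoding is
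\[
T=\Tab(m,K,\Delta,B),\qquad u=x+r,\qquad V=\Delta x+(K+r\Delta).
\]
The string $T$ does not depend on $x$, and the other two parts are affine in $x$.

We have $V=K+u\Delta$, and $V$ is uniform and independent of $(r,B,\Delta)$. Condition on $(r,B,V)$. By Lemma~\ref{lem:digits}, the decoder recovers $B^{\dig_m(u)}$, and hence $W^x$. By the same lemma, $T$ can be simulated from $(u,V,B^{\dig_m(u)})$: zero the inactive labels, sample $\Delta$, and set $K=V-u\Delta$. Next, for each fixed $r$, the labels $B^{\dig_m(u)}$ can be simulated from $W^x$ by Lemma~\ref{lem:formula}. Finally, $(u,V)$ is uniform.

So the new encoding can be efficiently decoded to the old one and efficiently simulated from it, with small error. It inherits the correctness of the given DRE, and also its privacy, whether statistical or computational.
\end{proof}

\subsection{Periodic symmetric functions}

\corperiodic*

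\begin{proof}
Write $f(x)=F(s)$, where $s=\sum_ix_i\bmod q$, and put $\ell=\lceil\log_2q\rceil$. By~\cite[Theorem~1]{BPP26}, every Boolean function on $\ell$ bits has a DRE with zero error and size $2^{O(\log^2\ell)}$. Apply this to $F$, and then apply Theorem~\ref{thm:affine}. We obtain an affine encoding $(T,\alpha s+\beta)$ of $F$ over $\Z_q$, with error $2^{-\kappa}$ and size $\kappa^{O(1)}2^{O(\log^2\ell)}$.

Choose vectors $\beta_1,\ldots,\beta_n$ uniformly subject to $\sum_i\beta_i=\beta$, and define
\[
Z_i^b=(T,\ \alpha b+\beta_i).
\]
Given $(T,\alpha,\beta)$, the second components of $Z^x$ are uniform subject to having sum $\alpha s+\beta$. Hence $Z^x$ determines $(T,\alpha s+\beta)$ and can be simulated exactly from it. This is a DRE of $f$ with the stated error and label length.
\end{proof}

\end{document}
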